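\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Uniqueness of $G_2$-instantons]{Uniqueness of $G_2$-Instantons on the Bryant--Salamon Spinor Bundle of $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all $G_2$-instantons with structure group $SU(2)$ on the Bryant--Salamon manifold $S^3\times\R^4$ that are asymptotic to the canonical Hermitian Yang-Mills connection on the nearly K\"ahler $S^3\times S^3$. They are the invariant connections found by Clarke, by Lotay and Oliveira, and by Stein and Turner. Nothing is assumed about symmetry, unobstructedness, topological charge or the rate of convergence.
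\end{abstract}

\maketitle

\section{Introduction}

On a manifold with holonomy $G_2$, a connection is called an instanton if its curvature takes values in the holonomy algebra $\mathfrak{g}_2\subseteq\Lambda^2$. Donaldson and Thomas \cite{DT} proposed to obtain invariants from the moduli spaces of these connections. Many examples are now known, but it is much harder to decide whether a given list of examples is the whole moduli space.

We answer this question for the spinor bundle $X$ of $S^3$, with the complete metric of Bryant and Salamon \cite{BS}. Let $r$ be the squared radius in the fibres. The group $SU(2)^3$ acts on $X$ by isometries, and for $r>0$ its orbits are the level sets $\Sigma_r$ of $r$. Each is a copy of $\Sigma=SU(2)^3/\Delta\cong S^3\times S^3$, where $\Delta$ is the diagonal subgroup. The metric is asymptotic to the cone over the nearly K\"ahler structure on $\Sigma$. The principal $SU(2)$-bundle $\mathcal{P}=SU(2)^3\to\Sigma$ has a canonical connection $\widetilde A$, which is Hermitian Yang-Mills.

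\begin{defn}
A connection $A$ on a principal $SU(2)$-bundle $\mathcal{E}\to X$ is \emph{asymptotic to $\widetilde A$} if there are isomorphisms $\mathcal{E}|_{\Sigma_r}\cong\mathcal{P}$ under which $A|_{\Sigma_r}$ converges to $\widetilde A$ in $C^\infty$ as $r\to\infty$.
\end{defn}

The first instantons of this kind were constructed by Clarke \cite{C}. In his notation they are
\begin{equation}\label{eqn:clarke}
d+f(r)\,\mathrm{Im}(a\bar\alpha),\qquad f(r)=\frac{2}{3(r+1)+C(r+1)^{1/3}},\qquad C>-3.
\end{equation}
Lotay and Oliveira \cite{LO} showed that as $C\to-3$ these connections bubble along the zero section and converge to a further instanton. Stein and Turner \cite{ST} found that this limit is the midpoint of a second family $T'_{y_0}$, $-1<y_0<1$, and they classified the $SU(2)^3$-invariant instantons with quadratic curvature decay. Using the deformation theory of Driscoll \cite{D}, they also proved that an instanton that converges to $\widetilde A$ at a polynomial rate belongs to one of the two families, \emph{provided that its deformations are unobstructed}. We show that there are no other solutions at all.

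\begin{thm}\label{thm:main}
Let $A$ be a smooth $G_2$-instanton with structure group $SU(2)$ on $X$ that is asymptotic to $\widetilde A$. Then $A$ is invariant under $SU(2)^3$. It is gauge equivalent to exactly one of the connections \eqref{eqn:clarke} with $C>-3$, or $T'_{y_0}$ with $-1<y_0<1$.
\end{thm}

This is proved in Section \ref{sec:class}. No framing at infinity is fixed, so the theorem covers every topological charge. In particular, although the connections \eqref{eqn:clarke} are modelled on the basic instanton on the fibres $\R^4$, they have no multi-instanton analogues with the same limit.

The proof compares $A$ with its average over $SU(2)^3$, taken in the radial gauge. A monotonicity formula and Hardy's inequality show that, if the two differ, then a certain energy on $\Sigma_r$ is smaller for $A$ than for its average, and that this persists as $r$ decreases. This will contradict the smoothness of $A$ along the zero section. Hardy's inequality alone is too weak for small $r$, where instantons can concentrate in the fibres. We therefore add to the energy the Chern-Simons invariant of the spheres in the fibres, and use the following sharp inequality.

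\begin{thm}\label{thm:sphere}
Among all $SU(2)$-connections on the round sphere $S^3=SU(2)$ with a given Chern-Simons invariant in $\R/\Z$, the Yang-Mills energy is minimised by a connection $z\,g^{-1}dg$ with $0\leq z\leq1$.
\end{thm}

This is proved in Section \ref{sec:CS}, where we also obtain a version for families of connections.

Several ingredients come from earlier work. The identity in Proposition \ref{prop:identity} is a form of the monotonicity formula of Price \cite{P}; on the cone it expresses the gradient flow structure studied in \cite{HILP}. Hardy's inequality is used in a similar spirit to prove uniqueness of Ginzburg--Landau vortices in \cite{INSZ}. The proof of Theorem \ref{thm:sphere} follows the pattern of the gap theorems in \cite{BL,GKS} and rests on an inequality of Dolbeault and Esteban \cite{DE}. The Casimir identity of Section \ref{sec:asymp} is a version of the formulae in \cite{CH,D}. We do not address whether $\Sigma$ carries other non-flat Hermitian Yang-Mills $SU(2)$-connections, which might be the limits of other instantons on $X$.

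\section{Gauge theory on the manifold of Bryant and Salamon}\label{sec:setup}

A connection $A$ on a $G_2$-manifold with $3$-form $\gamma$ is an instanton if $*\gamma\wedge F_A=0$. Equivalently, $F_A$ is orthogonal to $v\lrcorner\gamma$ for every vector $v$. Instantons satisfy the Yang-Mills equations.

We identify $\mathfrak{su}(2)$ with $\mathrm{Im}\,\Ham$, with orthonormal basis $(e_1,e_2,e_3)=(i,j,k)$. Let $\theta_1,\theta_2,\theta_3$ be the Maurer-Cartan forms of the factors of $SU(2)^3$ and set
\[
\phi=\tfrac12(\theta_1+\theta_2),\qquad \omega=\tfrac12(\theta_1-\theta_2)=\sum\omega^ae_a,\qquad \tau=\theta_3-\phi=\sum\tau^ae_a .
\]
Then $\phi$ is a connection on $\mathcal{P}$, with
\[
d\phi+\phi\wedge\phi=-\omega\wedge\omega,\qquad d_\phi\omega=0,\qquad d_\phi\tau=\omega\wedge\omega-\tau\wedge\tau,
\]
and $\widetilde A=\phi+\frac13\tau$. The form $\varpi=\sum\omega^a\wedge\tau^a$ descends to $\Sigma$ and satisfies $d\varpi=-6\omega^{123}+2\sum_{cyc}\omega^1\wedge\tau^{23}$. The map $(g_1,g_2,g_3)\mapsto g_1g_2^{-1}$ fibres $\Sigma$ over $S^3$. The metric $4|\omega|^2$ on the base and the metric $|\tau|^2$ on the fibres both have curvature $1$.

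The complement of the zero section in $X$ is $\R\times\Sigma$, with coordinate $s=\log r$. A prime will denote $\partial/\partial s$. The Bryant--Salamon structure is, up to scale and the sign of $\gamma$,
\[
\gamma=24\sqrt3\,\omega^{123}-4\sqrt3\,d(r\varpi),\qquad g_\gamma=P^2\big(\tfrac14ds^2+|\tau|^2\big)+Q^2|\omega|^2,
\]
where $P^2=4r(1+r)^{-1/3}$ and $Q^2=12(1+r)^{2/3}$. The metric will enter only through
\[
k=\frac{P^2}{Q^2}=\frac{r}{3(1+r)}\in(0,\tfrac13),\qquad k'=k(1-3k).
\]

Every $SU(2)$-bundle on $X$ is trivial, as is $\mathcal{P}$. By radial parallel transport, a connection on $X$ can thus be written on $\R\times\Sigma$ as a path of connections on $\mathcal{P}$,
\[
A=\phi+\sum\xi_a\tau^a+\sum\eta_a\omega^a .
\]
We call this a \emph{radial gauge}. The curvature is
\[
F_A=ds\wedge\sum(\xi_a'\tau^a+\eta_a'\omega^a)+2\sum_{cyc}(U_1\tau^{23}+V_1\omega^{23})+2\sum M_{ab}\,\omega^a\wedge\tau^b .
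\]
All coefficients are $\mathrm{Im}\,\Ham$-valued functions on $\R\times SU(2)^3$. We put $S_{ab}=\frac12(M_{ab}+M_{ba})$ and $N_1=M_{32}-M_{23}$, and define $N_2,N_3$ cyclically. For triples such as $\xi,\eta,U,V,N$, and for $S$, we use the normalisation
\[
\langle U,V\rangle=\tfrac13\sum U_a\cdot V_a,\qquad |S|^2=\tfrac13\sum|S_{ab}|^2,
\]
so that the triple $\one=(e_1,e_2,e_3)$ has length $1$. Functions on $\Sigma$ or $S^3$ are always integrated against the invariant probability measure. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm on $\Sigma$.

\begin{lemma}
The connection $A$ is a $G_2$-instanton if and only if
\begin{equation}\label{eqn:inst}
\xi'=U-kV,\qquad \eta'=N,\qquad \textstyle\sum S_{aa}=0 .
\end{equation}
\end{lemma}

\begin{proof}
In the orthonormal coframe $dt=\frac12P\,ds$, $\sigma^a=Q\omega^a$, $\rho^a=-P\tau^a$ we have $\gamma=dt\wedge\sum\sigma^a\wedge\rho^a+\sigma^{123}-\sum_{cyc}\sigma^1\wedge\rho^{23}$. The forms $v\lrcorner\gamma$ are spanned by
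\[
\sigma^{23}-\rho^{23}-dt\wedge\rho^1,\qquad dt\wedge\sigma^1-\sigma^2\wedge\rho^3+\sigma^3\wedge\rho^2,\qquad \textstyle\sum\sigma^a\wedge\rho^a
\]
and their cyclic permutations. Orthogonality to these gives the three equations.
\end{proof}

The invariant connections on $\mathcal{P}$ are $\phi+x\tau+y\omega$ with $x,y\in\R$. For these $S=0$ and $(U,V,N)=(U_0\one,V_0\one,N_0\one)$, where
\begin{equation}\label{eqn:UVN}
U_0=x^2-x,\qquad V_0=x+y^2-1,\qquad N_0=-2xy .
\end{equation}
The invariant instantons are therefore given by $x'=U_0-kV_0$, $y'=N_0$. This is the system of \cite{LO,ST}, with $(f_+,f_-)=(1-x,y)$ in the notation of \cite{ST}. Clarke's solutions are $(x,y)=(1-rf(r),0)$, and $T'_{y_0}$ is the solution that tends to $(0,y_0)$ as $r\to0$. We shall use the following result.

\begin{thm}[Stein and Turner {\cite[Theorem A]{ST}}]\label{thm:ST}
The non-flat $SU(2)^3$-invariant $G_2$-instantons on $X$ with structure group $SU(2)$ and quadratic curvature decay are the connections \eqref{eqn:clarke} and the connections $T'_{y_0}$ with $|y_0|<1$. All of them are asymptotic to $\widetilde A$.
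\end{thm}

We now introduce the two quantities that we will follow along the path. The first is
\[
E=(U,V)+\tfrac12\|S\|^2-\tfrac14\|N\|^2 .
\]
On invariant connections it equals
\[
E_0(x,y)=U_0V_0-\tfrac14N_0^2=x\big((1-x)^2-y^2\big),
\]
and $\partial_xE_0=3U_0-V_0$, $\partial_yE_0=N_0$.

For the second, restrict $A$ to a fibre of $\Sigma\to S^3$. There $\phi$ is a trivial connection and $\tau=g_3^{-1}dg_3$. Let $c$ be the Chern-Simons functional of the fibre, normalised to vanish at $\phi$ and to have first variation
\begin{equation}\label{eqn:varCS}
\delta c=\int_{\text{fibre}}\langle U,\delta\xi\rangle .
\end{equation}
Its value on $z\,g^{-1}dg$ is
\[
c_0(z)=\tfrac13z^3-\tfrac12z^2 .
\]
Since $c_0(1)=-\frac16$, gauge transformations change $c$ by elements of $\frac16\Z$. For each $s$ we obtain a smooth function $c$ on the base $S^3$, and we denote its mean by $\bar c$.

\begin{prop}\label{prop:identity}
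Let $A$ be a $G_2$-instanton. Then
\begin{equation}\label{eqn:Eprime}
E'=(U-kV,3U-V)+\|N\|^2,\qquad \bar c\,'=(U,U-kV).
\end{equation}
Hence, for all real numbers $\lambda$ and $\Lambda$,
\begin{equation}\label{eqn:master}
\begin{split}
E'+\lambda E+(\Lambda-3)\bar c\,'={}&\Lambda\|U\|^2+(\lambda-1-k\Lambda)(U,V)+k\|V\|^2\\
&+\tfrac\lambda2\|S\|^2+\big(1-\tfrac\lambda4\big)\|N\|^2 .
\end{split}
\end{equation}
\end{prop}

\begin{proof}
The $4$-form $\Theta=-\mathrm{Re}(F_A\wedge F_A)$ is closed, so by Stokes' theorem
\[
\frac{d}{ds}\int_\Sigma\Theta\wedge\varpi=\int_\Sigma(\partial_s\lrcorner\Theta)\wedge d\varpi .
\]
Using $\sum S_{aa}=0$, we find on each slice that
\begin{align*}
\Theta\wedge\varpi&=24\big(\langle U,V\rangle+\tfrac12|S|^2-\tfrac14|N|^2\big)\,\omega^{123}\wedge\tau^{123},\\
(\partial_s\lrcorner\Theta)\wedge d\varpi&=24\big(\langle\xi',3U-V\rangle+\langle\eta',N\rangle\big)\,\omega^{123}\wedge\tau^{123}.
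\end{align*}
With \eqref{eqn:inst} this gives the formula for $E'$. The formula for $\bar c\,'$ follows from \eqref{eqn:varCS}, and \eqref{eqn:master} is a linear combination of these with the definition of $E$.
\end{proof}

\section{The Chern-Simons invariant of the fibres}\label{sec:CS}

Let $q(z)=z(1-z)$, so that $dc_0/dz=-q$. We define a function $I$ of period $\frac16$ on $\R$ by
\[
I(c_0(z))=q(z)^2,\qquad 0\leq z\leq1 .
\]
Its derivative at $c_0(z)$ is $2(2z-1)$. Thus $I$ is $2$-Lipschitz and is concave on $[-\frac16,0]$. It is an increasing concave function of the distance to $\frac16\Z$, and so it is subadditive.

We need one inequality on the unit sphere. The case $d=p=3$ of \cite[Theorem 1]{DE} says that, for $u\in H^1(S^3)$ with $\|u\|_{L^2}=1$,
\[
\int|\nabla u|^2\geq\frac{6}{a}\big(\|u\|_{L^3}^{a}-1\big),\qquad a=\frac{78}{25}.
\]
The right hand side is increasing in $a$, so we may replace $a$ by $3$. By homogeneity,
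\begin{equation}\label{eqn:GN}
\int|u|^3\leq Y^3+\frac Y2\int|\nabla u|^2,\qquad Y=\|u\|_{L^2}.
\end{equation}

We can now restate and prove Theorem \ref{thm:sphere}.

\begin{thm}\label{thm:iso}
Every $SU(2)$-connection on the unit sphere $S^3$, with curvature $2\sum_{cyc}U_1\tau^{23}$, satisfies $\int|U|^2\geq I(c)$.
\end{thm}

\begin{proof}
Suppose not. The functional $\int|U|^2-I(c)$ is gauge invariant, and along a minimising sequence the curvature is bounded in $L^2$. By Uhlenbeck's theorem \cite{U}, a subsequence converges weakly in $W^{1,2}$ after gauge transformations. The functional $c$ is continuous for this convergence, so the negative infimum is attained at some $A$. There $I(c)>0$, so $c\equiv c_0(z)$ modulo $\frac16\Z$ with $0<z<1$. In particular $A$ is not flat, and $Y=\|U\|_{L^2}$ satisfies
\begin{equation}\label{eqn:Ysmall}
0<Y<q(z)\leq\tfrac14 .
\end{equation}

Regard $U$ as the $1$-form $\sum U_a\tau^a=\frac12{*F_A}$. The Euler-Lagrange equation and the Bianchi identity are
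\[
*d_AU=mU,\qquad d_A^*U=0,\qquad m=2(2z-1).
\]
In local Coulomb gauges this is a subcritical elliptic system for $A$, so we may take $A$ to be smooth. We have $\nabla_aU_b=T_{ab}+\frac m2\epsilon_{abc}U_c$ with $T$ symmetric. The second term does not contribute to $\nabla|U|^2$. Hence
\[
|\nabla U|^2=|T|^2+\tfrac12m^2|U|^2\geq\big|\nabla|U|\big|^2+\tfrac12m^2|U|^2 .
\]
In the Weitzenb\"ock formula the Ricci term is $2|U|^2$, and the term containing $F_A$ has absolute value
\[
\tfrac13\Big|\sum F_{ab}\cdot[U_a,U_b]\Big|=8\,|U_1\cdot(U_2\times U_3)|\leq8|U|^3 .
\]
Thus $m^2Y^2\geq\int|\nabla U|^2+2Y^2-8\int|U|^3$. Since $2-\frac12m^2=8q(z)$, inequality \eqref{eqn:GN} gives
\[
\int\big|\nabla|U|\big|^2+8q(z)Y^2\leq8\int|U|^3\leq8Y^3+4Y\int\big|\nabla|U|\big|^2 .
\]
This contradicts \eqref{eqn:Ysmall}.
\end{proof}

We wish to average this inequality over the base. As $I$ is concave, this costs a term in the gradient of $c$. The next two results determine the cost. Put $\varepsilon(Z)=\min(\frac23Z,\frac16)$.

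\begin{lemma}\label{lem:smooth}
Let $z:S^3\to[0,1]$ be Lipschitz and define $Z\in[0,1]$ by $c_0(Z)=\int c_0(z)$. Then
\[
q(Z)^2-\int q(z)^2\leq\varepsilon(Z)\int|\nabla z|^2 .
\]
\end{lemma}

\begin{proof}
We may assume $0<Z<1$. Let $m=\int z$. At the point $c_0(z)$, the tangent line to $I$ at $c_0(m)$ exceeds $I$ by $\int_m^z4q(t)(t-m)\,dt$, which lies between $0$ and $\frac12(z-m)^2$. The left hand side is therefore at most $\frac12\int(z-m)^2$. By the Poincar\'e inequality this is at most $\frac16\int|\nabla z|^2$.

For the other bound let $Y=\|z\|_{L^2}\leq1$ and $\delta=\int z^3-Y^3\geq0$. The definition of $Z$ gives $\delta=3\int_Z^Yq(t)\,dt$. Thus $v=Z/Y\leq1$ and
\[
\delta/Y^2=\tfrac32(1-v^2)-Y(1-v^3).
\]
Also $v^2\geq\frac13$, because $\frac16t^2\leq-c_0(t)\leq\frac12t^2$ on $[0,1]$. Now $q^2=-2c_0-R$, where $R(t)=\frac43t^3-t^4$ has derivative $4tq(t)$. So $R(Y)-R(Z)\leq\frac43Y\delta$. By the Cauchy-Schwarz inequality, $\int z^4\geq(Y^3+\delta)^2/Y^2$. Hence
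\begin{align*}
q(Z)^2-\int q(z)^2=\int R(z)-R(Z)&\leq\delta\big[\tfrac43-\tfrac23Y-\delta/Y^2\big]\\
&=\delta\big[\tfrac43v-(1-v)(\tfrac16+\tfrac32v)+Y(\tfrac13-v^3)\big].
\end{align*}
Since $v^2\geq\frac13$, we have $Y(\frac13-v^3)\leq\frac13(1-v)$ and the last bracket is at most $\frac43v$. Finally $\frac43v\delta\leq\frac23Z\int|\nabla z|^2$ by \eqref{eqn:GN}.
\end{proof}

\begin{prop}\label{prop:scalar}
Let $c$ and $h$ be smooth functions on $S^3$ with $h>0$ and $h\geq I(c)$. If $\int c=c_0(Z)$ with $0<Z<1$, then
\[
q(Z)^2\leq\int h+\frac23Z\int\frac{|\nabla c|^2}{h}.
\]
\end{prop}

\begin{proof}
Fix $\varepsilon=\varepsilon(Z)$. For $p\geq0$, the infimum of $h+\varepsilon p^2/h$ over positive $h\geq I(c)$ is
\[
L(c,p)=\begin{cases}I(c)+\varepsilon p^2/I(c)&\text{if }\sqrt\varepsilon\,p<I(c),\\ 2\sqrt\varepsilon\,p&\text{otherwise.}\end{cases}
\]
This function is continuous, and it is convex and increasing in $p$. It suffices to show that $\mathcal{F}(c)=\int L(c,|\nabla c|)$ is at least $q(Z)^2$.

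\emph{Step 1.} We claim that if $c$ is any Lipschitz function with values in $[-\frac16,0]$ and mean $c_0(Y)$, $0<Y<1$, then
\begin{equation}\label{eqn:step1}
\mathcal{F}(c)\geq\min\big(1,\varepsilon/\varepsilon(Y)\big)\,q(Y)^2 .
\end{equation}
After contracting $c$ slightly towards its mean, we can write $c=c_0(z)$ with $z=e^t/(1+e^t)$ for a Lipschitz function $t$. Then $dz=q\,dt$ and $dc=-w\,dt$, where $w(t)=q(z)^2$. By the P\'olya-Szeg\H{o} inequality we may assume that $t$ is a non-increasing function of the polar angle $\vartheta\in[0,\pi]$. After a small perturbation that preserves the mean of $c$, its slope is bounded away from zero. The inverse function, extended by the constants $\pi$ and $0$, is a non-increasing Lipschitz function $\vartheta:\R\to[0,\pi]$.

Let $\Pi(\vartheta)=\frac2\pi\sin^2\vartheta$ and $m(\vartheta)=\int_0^\vartheta\Pi$. Changing variables, we obtain
\begin{equation}\label{eqn:inverse}
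\mathcal{F}=\int_\R w\,\Pi(\vartheta)\,\Gamma\big(|d\vartheta/dt|\big)\,dt,\qquad -c_0(Y)=\int_\R w\,m(\vartheta)\,dt,
\end{equation}
where $\Gamma(v)=2\sqrt\varepsilon$ for $v\leq\sqrt\varepsilon$ and $\Gamma(v)=v+\varepsilon/v$ for $v\geq\sqrt\varepsilon$. Fix a Lipschitz bound that is at least $\sqrt\varepsilon$ and is satisfied by $\vartheta$. Minimise the first integral in \eqref{eqn:inverse} among all non-increasing functions $\R\to[0,\pi]$ that satisfy this bound and the second equation. Since $\Gamma$ is convex and $w$ is integrable, a minimiser exists. We again call it $\vartheta$.

We show that $\zeta(t)=\vartheta(t)+\sqrt\varepsilon\,t$ is non-increasing on the non-empty interval where $0<\vartheta<\pi$. Otherwise this interval contains points $t_1<t_0<t_2$ with $\zeta(t_1)<\zeta(t_0)<\zeta(t_2)$. For $a\leq\zeta(t_0)\leq b$ define
\[
\tilde\vartheta(t)=\begin{cases}\min\big(\pi,\max(\vartheta(t),a-\sqrt\varepsilon\,t)\big)&t\leq t_0,\\ \max\big(0,\min(\vartheta(t),b-\sqrt\varepsilon\,t)\big)&t\geq t_0.\end{cases}
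\]
The change on $t\leq t_0$ increases $\int w\,m(\vartheta)\,dt$ by an amount that is continuous in $a$, is positive for $a=\zeta(t_0)$, and tends to zero as $a\to-\infty$. In the same way the change on $t\geq t_0$ decreases it. We choose $a$ and $b$ so that the two amounts are equal and positive. Then $\tilde\vartheta$ is a competitor. Where it differs from $\vartheta$, the factor $\Gamma$ takes its least value $2\sqrt\varepsilon$. Therefore
\[
\mathcal{F}(\tilde\vartheta)-\mathcal{F}(\vartheta)\leq2\sqrt\varepsilon\int_\R w\,\big(\Pi(\tilde\vartheta)-\Pi(\vartheta)\big)dt=2\sqrt\varepsilon\int_\R w\,\big(\Psi(\tilde\vartheta)-\Psi(\vartheta)\big)dt,
\]
where $\Psi=\Pi-2m\cot\vartheta_0$ and $\vartheta_0=\vartheta(t_0)$. The derivative of $\Psi$ is $2\Pi(\cot\vartheta-\cot\vartheta_0)$, so $\Psi$ strictly decreases as one moves away from $\vartheta_0$. Our modification moves the values of $\vartheta$ away from $\vartheta_0$. The last integral is thus negative, which is a contradiction.

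It follows that the minimiser runs from $\pi$ to $0$ with slope at most $-\sqrt\varepsilon$. Its inverse defines a Lipschitz function $z$ on $S^3$ with $\int c_0(z)=c_0(Y)$, and the minimum value is $\int(q(z)^2+\varepsilon|\nabla z|^2)$. Lemma \ref{lem:smooth} now gives \eqref{eqn:step1}.

\emph{Step 2.} For general $c$, consider those functions
\[
c^{(n)}=\max\big(-\tfrac16,\min(0,c-\tfrac n6)\big),\qquad n\in\Z,
\]
that are not identically $0$ or $-\frac16$. There are finitely many. Their sum differs from $c$ by a constant in $\frac16\Z$, and $\mathcal{F}(c)=\sum\mathcal{F}(c^{(n)})$. Replacing $c^{(n)}$ by $-\frac16-c^{(n)}$ changes neither $\mathcal{F}(c^{(n)})$ nor $I(\int c^{(n)})$. So \eqref{eqn:step1} holds for $c^{(n)}$ with a number $Y_n\in(0,\frac12]$ such that $q(Y_n)^2=I(\int c^{(n)})$.

If $\varepsilon(Y_n)\leq\varepsilon$ for all $n$, the result follows from the subadditivity of $I$. If $\varepsilon(Y_n)>\varepsilon$ for some $n$, then $Z<Y:=\min(Y_n,\frac14)$ and
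\[
\mathcal{F}(c)\geq\frac ZY\,q(Y_n)^2\geq ZY(1-Y)^2\geq Z^2(1-Z)^2 .\qedhere
\]
\end{proof}

We return to a $G_2$-instanton in a radial gauge. Define $Z=Z(s)\in[0,1]$ by $c_0(Z)=\bar c$ if $-\frac16\leq\bar c\leq0$, by $Z=0$ if $\bar c\geq0$, and by $Z=1$ if $\bar c\leq-\frac16$. Put $J=q(Z)^2$. This is a $2$-Lipschitz function of $\bar c$.

\begin{prop}\label{prop:static}
For every $s$ and every real number $n$,
\begin{align}
J&\leq\|U\|^2+\tfrac12Z\big(\|S\|^2+\|N\|^2\big),\label{eqn:static1}\\
J&\leq\|U\|^2+Z\big(\|S\|^2+\tfrac14\|N-nU\|^2\big).\label{eqn:static2}
\end{align}
\end{prop}

\begin{proof}
We may assume $0<Z<1$. Parametrise a fibre by $g_3$, with $(g_1,g_2)$ fixed. Given a unit vector on the base, we can choose $(g_1,g_2)$ so that the vector has a lift $v$ with $\omega(v)=\frac12e_1$ and $\tau(v)=0$. On the fibre $v\lrcorner F_A=\sum M_{1b}\tau^b$. By \eqref{eqn:varCS}, the derivative of $c$ in this direction is $\int_{\text{fibre}}\langle U,B\rangle$, where
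\[
B=\big(S_{11},\ S_{12}-\tfrac12N_3,\ S_{13}+\tfrac12N_2\big).
\]
The product $\langle U,B\rangle$ does not change if $N$ is replaced by $N-nU$, and we make this replacement. Since $S$ is trace-free, $3|S|^2\geq\frac32|S_{11}|^2+2|S_{12}|^2+2|S_{13}|^2$. Hence for $t\geq\frac13$
\[
|B|^2\leq\frac{1+t}{2}|S|^2+\frac{1+t}{4t}|N-nU|^2 .
\]
Let $h=\delta+\int_{\text{fibre}}|U|^2$ with $\delta>0$. Then $h\geq I(c)$ by Theorem \ref{thm:iso}, and by the Cauchy-Schwarz inequality
\[
\int\frac{|\nabla c|^2}{h}\leq\frac{1+t}{2}\|S\|^2+\frac{1+t}{4t}\|N-nU\|^2 .
\]
We apply Proposition \ref{prop:scalar}, let $\delta\to0$, and take $t=\frac12$ and $t=2$.
\end{proof}

\section{A lower bound for the energy}\label{sec:lower}

In this section we use the smoothness of $A$ along the zero section. No condition at infinity is needed.

\begin{prop}\label{prop:lower}
Every smooth $G_2$-instanton on $X$ with structure group $SU(2)$ satisfies $E\geq J/\max(Z,k)$ for all $s$.
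\end{prop}

\begin{proof}
The curvature is bounded near the zero section, so $U=O(r)$, $V=O(1)$ and $M=O(r^{1/2})$ as $r\to0$. Thus $E=O(r)$. By Theorem \ref{thm:iso} and the connectedness of the base, $c$ is uniformly within $O(r^2)$ of a single element of $\frac16\Z$. Thus $J=O(r^2)$, and $\Phi=E-J/\max(Z,k)$ tends to zero as $r\to0$.

With $\lambda=1$ and $\Lambda=3$ the right hand side of \eqref{eqn:master} is non-negative. So $rE$ is non-decreasing and $E\geq0$. On the open set where $\Phi<0$ we therefore have $0<Z<1$, and $\Phi$ is locally Lipschitz. We show that almost everywhere on this set $\Phi'+\lambda\Phi\geq0$ for some $\lambda\geq0$. Then $\Phi$ is non-decreasing wherever it is negative. As $\Phi\to0$ when $s\to-\infty$, the set must be empty.

Where $Z\geq k$ we have $\Phi=E-Z(1-Z)^2$ and $\Phi'=E'+(\Lambda-3)\bar c\,'$ with $\Lambda=1/Z$. Take $\lambda=1-k/Z\in[0,1]$. By \eqref{eqn:master} and \eqref{eqn:static1},
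\[
\Phi'+\lambda\Phi\geq k\|V-U/Z\|^2+\frac\lambda Z\Big(\|U\|^2+\tfrac12Z\big(\|S\|^2+\|N\|^2\big)-J\Big)\geq0 .
\]

Where $Z<k$ we have $\Phi=E-J/k$ and
\[
\Phi'=E'+(\Lambda-3)\bar c\,'+(1-3k)J/k,\qquad k\Lambda=2+3k-4Z .
\]
Take $\lambda=k\Lambda-1\in[\frac23,2]$ and put $\mu=(\lambda-1+3k)/k=6-4Z/k>0$. By \eqref{eqn:master},
\[
\Phi'+\lambda\Phi=k\|V-U/k\|^2+\frac\lambda k\|U\|^2+\frac\lambda2\|S\|^2+\Big(1-\frac\lambda4\Big)\|N\|^2-\mu J .
\]
We have $\mu\leq\lambda/k$, and so $\mu Z\leq\lambda$. Also $\mu Z\leq\frac94k<1\leq2-\frac\lambda2$. By \eqref{eqn:static1} the right hand side is non-negative.
\end{proof}

We will use this in terms of the modified energy
\[
G=E+p\,\bar c,\qquad G_0(x,y)=E_0(x,y)+p\,c_0(x),\qquad p=\frac3r=\frac1k-3 .
\]

\begin{lemma}\label{lem:G}
If $Z\leq k$ then $G\geq0$. If $k\leq Z<1$ then $G\geq G_0(Z,0)$.
\end{lemma}

\begin{proof}
In the first case $\bar c\geq-\frac12Z^2$, so Proposition \ref{prop:lower} gives
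\[
kG\geq Z^2\big((1-k)^2-\tfrac12(1-3k)\big)\geq0 .
\]
In the second case it gives $E\geq E_0(Z,0)$, and $\bar c=c_0(Z)$.
\end{proof}

\section{Asymptotic behaviour of the instantons}\label{sec:asymp}

In a radial gauge, the average of $A$ over $SU(2)^3$ is $\phi+x\tau+y\omega$, where $x=(\xi,\one)$ and $y=(\eta,\one)$. We write
\[
\hat\xi=\xi-x\one,\qquad \hat\eta=\eta-y\one .
\]
The purpose of this section is to prove that these differences decay quickly.

\begin{prop}\label{prop:decay}
A $G_2$-instanton that is asymptotic to $\widetilde A$ has a radial gauge in which $(x,y)\to(\frac13,0)$ as $r\to\infty$, and in which $\hat\xi$ and $\hat\eta$ are $O(r^{-\sigma})$ in $C^l$ for every $l$ and every $\sigma<\frac43$.
\end{prop}

Let $X^j_a$ be the left-invariant vector field on the $j$-th factor with $\theta_j(X^j_a)=\frac12e_a$. With $\zeta=\frac12(-1+\sqrt{-3})$, put
\[
W_a=\zeta X^1_a+\bar\zeta X^2_a+X^3_a,\qquad H_a=X^1_a+X^2_a+X^3_a,\qquad \mathcal{C}=-\sum_{a,j}(X^j_a)^2 .
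\]
The fields $W_a,\overline W_a$ span the complexified horizontal space of $\widetilde A$, and
\[
[W_a,W_b]=\epsilon_{abc}\overline W_c,\qquad[\overline W_a,W_b]=\epsilon_{abc}H_c,\qquad[H_a,W_b]=\epsilon_{abc}W_c .
\]
The Casimir operator $\mathcal{C}$ vanishes on constants, and its other eigenvalues are at least $\frac34$.

We describe a connection $\widetilde A+b$ on $\mathcal{P}$ by the triple $u_a=b(W_a)$ of functions with values in $\mathrm{Im}\,\Ham\otimes\mathbb{C}$. In this section a bar denotes conjugation in $\mathbb{C}$. Using vector notation for the index $a$, define
\[
Du=\overline W\times\bar u,\qquad \dv u=\overline W\cdot u .
\]
The operator $D$ is real-linear and symmetric. We have $\tau(W_a)=\frac34e_a$ and $\omega(W_a)=\frac14\sqrt{-3}\,e_a$, so the equations \eqref{eqn:inst} are equivalent to
\[
F_A(\partial_s,W_1)=\tfrac23F_A(\overline W_2,\overline W_3)+\frac{V_1}{4(1+r)},\qquad \sum F_A(\overline W_a,W_a)=0
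\]
and cyclic permutations. In terms of $u$ and $v_a=F_A(\partial_s,W_a)$ they read
\begin{equation}\label{eqn:complex}
v=\tfrac23(Du-u)+Q_1(u)+\frac{V}{4(1+r)},\qquad \mathrm{Im}\dv u=Q_2(u),
\end{equation}
where $Q_1$ and $Q_2$ are homogeneous quadratic polynomials.

\begin{lemma}\label{lem:spectrum}
On triples of mean zero, $D$ has no eigenvalue in $(-1,1)$. For all triples,
\begin{equation}\label{eqn:elliptic}
\|u\|_{H^1}\leq C\big(\|Du-u\|+\|\dv u\|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $-\overline W\cdot W=\frac32\mathcal{C}+\frac12H\cdot H$. The commutation relations then give $\dv Du=\overline{\dv u}$ and
\[
D^2u=\overline W\times(W\times u)=W(\dv u)+\tfrac32\mathcal{C}u+\big(H\times u+\tfrac12(H\cdot H)u\big).
\]
The last bracket vanishes. Indeed, the equivariance of $b$ says that $H_cu=(R_c+T_c)u$, where $(R_cu)_a=\epsilon_{cad}u_d$ and $(T_cu)_a=-\frac12[e_c,u_a]$. The operators $R_c$ commute with the $T_c$, and $R\cdot R=T\cdot T=-2$. So $H\times u=-R\cdot(R+T)u=(2-R\cdot T)u$, while $\frac12(H\cdot H)u=(R\cdot T-2)u$. Thus
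\begin{equation}\label{eqn:casimir}
D^2u=W(\dv u)+\tfrac32\mathcal{C}u .
\end{equation}

If $Du=\lambda u$ with $|\lambda|<1$, then $\lambda\dv u=\overline{\dv u}$ forces $\dv u=0$. Hence $\frac32\mathcal{C}u=\lambda^2u$. The non-zero eigenvalues of $\frac32\mathcal{C}$ are at least $\frac98$, so $u$ is constant. This proves the first claim.

By \eqref{eqn:casimir} we have $\frac32(\mathcal{C}u,u)=\|Du\|^2+\|\dv u\|^2$, which gives \eqref{eqn:elliptic} with an extra term $C\|u\|$. If $Du=u$ and $\dv u=0$ then $\frac32\mathcal{C}u=u$, and so $u=0$. The extra term can therefore be removed by Rellich's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
We first obtain some positive rate of convergence. The letters $\delta$ and $C$ denote small and large positive constants.

The connection $\widetilde A$ is irreducible. By the slice theorem we can choose the isomorphisms $\mathcal{E}|_{\Sigma_r}\cong\mathcal{P}$, for large $r$ and smoothly in $r$, so that $A=\widetilde A+b+\chi\,ds$ with $u\to0$ in $C^\infty$ and with the Coulomb condition $\mathrm{Re}\dv u=0$. By \eqref{eqn:complex} and \eqref{eqn:elliptic}, $\|u\|_{H^1}\leq C\|v\|+C/r$. By \eqref{eqn:Eprime}, $E'\geq\delta\|v\|^2-C/r$. Hence
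\begin{equation}\label{eqn:loj}
E'\geq\delta\|u\|_{H^1}^2-C/r .
\end{equation}
The functional $E$ is invariant and $(\frac13,0)$ is a critical point of $E_0$. So $\widetilde A$ is a critical point of $E$, and $e=E_0(\frac13,0)-E$ satisfies $|e|\leq C\|u\|_{H^1}^2$. Then \eqref{eqn:loj} gives $e'\leq-\delta e+C/r$, so $e\leq Cr^{-\delta}$. Integrating \eqref{eqn:loj}, we get $\int_s^\infty\|u\|^2\leq Cr^{-\delta}$.

We have $v=u'-W\chi-[u,\chi]$. Applying $\mathrm{Re}\dv$ eliminates $u'$ and leaves an equation for $\chi$ whose operator is a small perturbation of the invertible Laplacian of $\widetilde A$. Thus $\|\chi\|_{H^{l+1}}\leq C_l\|v\|_{H^l}$, and $u'$ is bounded. The integral bound then implies $\|u\|=O(r^{-\delta})$, with a smaller $\delta$. Since $\|u\|_{H^l}^2\leq C_l\|u\|\,\|u\|_{H^{2l}}$, after halving $\delta$ the same holds for every Sobolev norm of $u$, and so for those of $v$ and $\chi$. The gauge transformation that solves $g'=-\chi g$ with $g(\infty)=1$ now puts $A$ in a radial gauge in which $u=O(r^{-\delta})$ in every $H^l$. We extend this gauge to all $r>0$ by parallel transport.

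In this gauge $v=u'$. Let $\hat u$ be $u$ minus its mean. The last two terms in the first equation of \eqref{eqn:complex} are constant when $u$ is constant. Therefore
\[
\hat u'=\tfrac23(D-1)\hat u+\mathcal{R},\qquad \|\mathcal{R}\|_{H^l}\leq C_l\,r^{-\delta}\|\hat u\|_{H^{l+1}} .
\]
The operator $D$ preserves the finite-dimensional eigenspaces of $\mathcal{C}$, and we use $\mathcal{C}$ to define the Sobolev norms. So there is a basis of eigenvectors of $D$ that is orthogonal in every $H^l$. By Lemma \ref{lem:spectrum}, the eigenvalues of $\frac23(D-1)$ on triples of mean zero lie in $(-\infty,-\frac43]\cup[0,\infty)$.

Suppose that $\hat u=O(r^{-\sigma})$ in every $H^l$, with $\sigma>0$. We integrate the components with non-negative eigenvalue from $s=\infty$, and the others from a fixed value of $s$. This gives $\hat u=O(r^{-\sigma_1})$ in every $H^l$, for all $\sigma_1<\min(\sigma+\delta,\frac43)$. Finitely many repetitions complete the proof.
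\end{proof}

\section{Classification of the $G_2$-instantons}\label{sec:class}

In this section we prove Theorem \ref{thm:main}. We work in the gauge of Proposition \ref{prop:decay}, so that $x$, $Z$ and $k$ all tend to $\frac13$ as $r\to\infty$. Let $U_0,V_0,N_0$ be given by \eqref{eqn:UVN}, and put
\[
\hat U=U-U_0\one,\quad \hat V=V-V_0\one,\quad \hat N=N-N_0\one,\quad \alpha=(\hat U,\one),\quad\beta=(\hat V,\one).
\]
When the curvature is expanded about the averaged connection, the terms linear in $(\hat\xi,\hat\eta)$ have mean zero. So $\alpha$ is the mean of $\frac13\sum_{cyc}e_1\cdot(\hat\xi_2\times\hat\xi_3)$, and similarly for $\beta$. Also, $\hat\xi'$ and $\hat\eta'$ are obtained from $\hat U-k\hat V$ and $\hat N$ by subtracting their means. Hence
\begin{equation}\label{eqn:basic}
|\alpha|\leq\|\hat\xi\|^2,\qquad|\beta|\leq\|\hat\eta\|^2,\qquad\|\hat\xi'\|\leq\|\hat U-k\hat V\|,\qquad\|\hat\eta'\|\leq\|\hat N\| .
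\end{equation}

We compare $A$ with its average by means of
\[
K=G-G_0(x,y),\qquad \mathcal{K}=K+\tfrac43\|\hat\xi\|^2+\nu\|\hat\eta\|^2,\qquad \nu=\tfrac14(1+k)^2,
\]
and we measure the difference by
\[
\mathcal{D}=\|\hat U\|^2+k\|\hat V\|^2+\|\hat\xi\|^2+\|\hat\eta\|^2 .
\]
Let $\mathcal{T}$ be the open triangle $0<x<1-|y|$. Its vertices are the three flat connections $\theta_j$, and $E_0$ vanishes on its boundary.

\begin{prop}\label{prop:monotone}
There is a constant $\delta>0$ such that $\mathcal{K}'+2\mathcal{K}\geq\delta\mathcal{D}$ for every $s$ at which $(x,y)\in\mathcal{T}$ and $Z\leq k$, and also for all sufficiently large $s$.
\end{prop}

\begin{proof}
Since $p'=-p$, identity \eqref{eqn:master} with $\lambda=2$ and $\Lambda=1/k$ gives
\[
G'+2G=\tfrac1k\|U\|^2+k\|V\|^2+\tfrac12\|N\|^2+\|S\|^2+p\,\bar c .
\]
The averages of \eqref{eqn:inst} are $x'=U_0-kV_0+\alpha-k\beta$ and $y'=N_0+(\hat N,\one)$. We have $\partial_xG_0=\frac1k(U_0-kV_0)$ and $\partial_yG_0=N_0$. So along the path
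\[
G_0'+2G_0=\tfrac1kU_0^2+kV_0^2+\tfrac12N_0^2+\tfrac1k(U_0-kV_0)(\alpha-k\beta)+N_0(\hat N,\one)+p\,c_0(x).
\]
Subtracting, and writing $j=-U_0-kV_0=x(1-x)+k(1-x-y^2)$, we obtain
\begin{equation}\label{eqn:K}
\begin{split}
K'+2K={}&\tfrac1k\|\hat U\|^2+k\|\hat V\|^2+\tfrac12\|\hat N\|^2+\|S\|^2\\
&-\tfrac jk\alpha-j\beta+p\big(\bar c-c_0(x)\big).
\end{split}
\end{equation}

Suppose that $(x,y)\in\mathcal{T}$ and $Z\leq k$. We claim that
\begin{equation}\label{eqn:mu}
p\big(\bar c-c_0(x)\big)\geq-\mu\,(J-U_0^2)\quad\text{for some $\mu$ with}\quad\frac p2\leq\mu\leq\frac{p}{2(1-2k)} .
\end{equation}
If $\bar c\geq c_0(x)$ this holds with $\mu=p/2$, since $J$ is $2$-Lipschitz in $\bar c$. Otherwise $x<Z\leq k$. The formula for the derivative of $I$ then gives $J-U_0^2\geq2(1-2k)(c_0(x)-\bar c)$, and \eqref{eqn:mu} holds with the largest value of $\mu$.

Next we apply \eqref{eqn:static2} with $n=2y/(1-x)$. Then $|n|\leq2$ and $N_0=nU_0$, so that
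\[
\|N-nU\|^2=\|\hat N-n\hat U\|^2\leq\tfrac32\|\hat N\|^2+12\|\hat U\|^2 .
\]
Hence
\[
J-U_0^2\leq(1+3k)\|\hat U\|^2+2U_0\alpha+k\|S\|^2+\tfrac38k\|\hat N\|^2 .
\]
We insert this in \eqref{eqn:mu} and \eqref{eqn:K}, and use $k\mu\leq\frac{1-3k}{2(1-2k)}\leq\frac12$. The result is
\begin{equation}\label{eqn:K2}
K'+2K\geq a_1\|\hat U\|^2+k\|\hat V\|^2+a_2\|\hat N\|^2-\ell\alpha-j\beta,
\end{equation}
where
\[
a_1=\frac{1-4k+9k^2}{2k(1-2k)},\qquad a_2=\frac12-\frac{3(1-3k)}{16(1-2k)},
\]
\[
\ell=1-x-y^2+\Big(\frac1k-2\mu\Big)x(1-x).
\]
Since $0\leq\frac1k-2\mu\leq3$, on $\mathcal{T}$ we have
\[
0\leq\ell\leq(1-x)(1+3x)\leq\tfrac43,\qquad 0\leq j\leq(1-x)(x+k)\leq\nu .
\]

We also need the two inequalities
\begin{equation}\label{eqn:numbers}
\frac1{a_1}+k<\frac34,\qquad a_2>\nu\qquad\text{for }0\leq k\leq\tfrac13 .
\end{equation}
The first is equivalent to $3(1-4k)^2+k^2(11-36k)>0$. This is clear for $k\leq\frac{11}{36}$, and for larger $k$ the two terms are at least $\frac4{27}$ and $-\frac19$. The second is equivalent to $(1-3k)(1-4k)+8k^3>0$. This is clear for $k\leq\frac14$, and for larger $k$ the two terms are at least $-\frac1{48}$ and $\frac18$.

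By the Cauchy-Schwarz inequality,
\[
\|\hat U-k\hat V\|^2\leq\Big(\frac1{a_1}+k\Big)\big(a_1\|\hat U\|^2+k\|\hat V\|^2\big).
\]
So \eqref{eqn:basic}, \eqref{eqn:K2} and \eqref{eqn:numbers} give, for a constant $\delta_1>0$,
\begin{align*}
K'+2K\geq{}&\tfrac43\big(\|\hat\xi'\|^2-\|\hat\xi\|^2\big)+\nu\big(\|\hat\eta'\|^2-\|\hat\eta\|^2\big)\\
&+\delta_1\big(\|\hat U\|^2+k\|\hat V\|^2+\|\hat N\|^2\big).
\end{align*}
As $\nu'\geq0$, it follows that
\[
\mathcal{K}'+2\mathcal{K}\geq\tfrac43\|\hat\xi'+\hat\xi\|^2+\nu\|\hat\eta'+\hat\eta\|^2+\delta_1\big(\|\hat U\|^2+k\|\hat V\|^2+\|\hat N\|^2\big).
\]
By \eqref{eqn:basic}, the right hand side is at least a positive constant times $\mathcal{D}+\|\hat N\|^2$.

Finally let $s$ be large, with no assumption on the sign of $Z-k$. As $x$ and $Z$ are close to $\frac13$, the first inequality in \eqref{eqn:mu} holds with some $\mu\in[0,2p]$, and $p\to0$. The same calculation gives \eqref{eqn:K2} with coefficients $(a_1,a_2,\ell,j)$ that tend to $(3,\frac12,\frac43,\frac49)$. These are the values above at $k=x=\frac13$, $y=0$. The resulting error is $o(1)(\mathcal{D}+\|\hat N\|^2)$, and it can be absorbed.
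\end{proof}

\begin{prop}\label{prop:vanish}
We have $\hat\xi=\hat\eta=0$ for all sufficiently large $s$.
\end{prop}

\begin{proof}
The functionals $E$ and $\bar c$ are invariant, so at an invariant connection their derivatives vanish in directions of mean zero. Thus $\mathcal{K}$ is at least quadratic in $(\hat\xi,\hat\eta)$, and $r^2\mathcal{K}\to0$ as $r\to\infty$ by Proposition \ref{prop:decay}. We have $(r^2\mathcal{K})'=r^2(\mathcal{K}'+2\mathcal{K})$. So for large $s$, Proposition \ref{prop:monotone} gives
\begin{equation}\label{eqn:negative}
K(s)\leq\mathcal{K}(s)\leq-\delta\int_s^\infty\mathcal{D} .
\end{equation}
Suppose that the proposition is false. Then $K\leq\mathcal{K}<0$ for all large $s$.

We first show that $Z<k$ for all large $s$. By \eqref{eqn:Eprime} and \eqref{eqn:basic}, as $s\to\infty$,
\[
\big(\bar c-c_0(x)\big)'=(\hat U,\xi')=(\hat U,\hat U-k\hat V)+(U_0-kV_0)\alpha=O(\mathcal{D}).
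\]
Integrating from infinity and using \eqref{eqn:negative}, we get $|c_0(Z)-c_0(x)|\leq C|K|$, and so $|Z-x|\leq C|K|$. Now
\begin{equation}\label{eqn:G0}
G_0(x,y)=G_0(x,0)-xy^2,\qquad \partial_xG_0(x,0)=\tfrac1k(x-1)(x-k).
\end{equation}
If $Z\geq k$ for arbitrarily large $s$, then at these values Lemma \ref{lem:G} gives
\[
K\geq G_0(Z,0)-G_0(x,0)\geq-o(1)|Z-x|\geq-o(1)|K| .
\]
This is impossible, since $K<0$.

There is therefore a maximal interval $(s_0,\infty)$, with $s_0\geq-\infty$, on which $(x,y)\in\mathcal{T}$ and $Z<k$. On it $r^2\mathcal{K}$ is non-decreasing, by Proposition \ref{prop:monotone}. So $r^2K$ is bounded above by a negative constant as $s\to s_0$. There are three cases, and in each we apply Lemma \ref{lem:G}.
\begin{enumerate}
\item If $s_0=-\infty$, then $K\geq-G_0(x,y)\geq-1$ throughout. So $\liminf r^2K\geq0$ as $r\to0$.
\item If $(x,y)\in\partial\mathcal{T}$ at $s_0$, then $G_0(x,y)=p\,c_0(x)\leq0\leq G$ there. So $K(s_0)\geq0$.
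\item If $Z=k$ at $s_0$, then $G\geq G_0(k,0)$ there. By \eqref{eqn:G0} this is the maximum of $G_0$ on the closure of $\mathcal{T}$. So $K(s_0)\geq0$.
\end{enumerate}
Each case gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The metric is real analytic and $A$ is a Yang-Mills connection, so $A$ is analytic in local Coulomb gauges. These gauges define an analytic structure on $\mathcal{E}$. For large $s$, Proposition \ref{prop:vanish} says that our isomorphism with $\mathcal{P}$ carries $A$ to $\phi+x\tau+y\omega$, where $(x,y)$ solves an analytic ordinary differential equation. An isomorphism that carries one analytic connection to another is analytic, and so is its extension by radial parallel transport. Hence $\hat\xi$ and $\hat\eta$ are analytic, and they vanish for all $s$.

Thus $SU(2)^3$ acts on $\mathcal{E}$ away from the zero section and preserves $A$. Each element $g$ acts by a parallel section of the bundle of isomorphisms from $\mathcal{E}$ to $g^*\mathcal{E}$. Such a section extends smoothly across a submanifold of codimension $4$, so $A$ is invariant on all of $X$. It is not flat, and its curvature decays quadratically because $(x,y)$ is bounded at infinity. By Theorem \ref{thm:ST}, it belongs to one of the two families.

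Finally, for $(x,y)$ near $(\frac13,0)$ the gauge invariant functions $|U|^2=U_0^2$ and $\langle U,N\rangle=U_0N_0$ determine $x$ and $y$. Distinct members of the two families are therefore not gauge equivalent.
\end{proof}

\begin{thebibliography}{HILP}

\bibitem[BL]{BL} J.-P. Bourguignon and H.B. Lawson, {\em Stability and isolation phenomena for Yang-Mills fields}, Comm. Math. Phys. {\bf 79} (1981), 189--230.

\bibitem[BS]{BS} R.L. Bryant and S.M. Salamon, {\em On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. {\bf 58} (1989), 829--850.

\bibitem[CH]{CH} B. Charbonneau and D. Harland, {\em Deformations of nearly K\"ahler instantons}, Comm. Math. Phys. {\bf 348} (2016), 959--990.

\bibitem[C]{C} A. Clarke, {\em Instantons on the exceptional holonomy manifolds of Bryant and Salamon}, J. Geom. Phys. {\bf 82} (2014), 84--97, arXiv:1308.6358.

\bibitem[DE]{DE} J. Dolbeault and M.J. Esteban, {\em Improved interpolation inequalities and stability}, Adv. Nonlinear Stud. {\bf 20} (2020), 277--291, arXiv:1908.08235.

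\bibitem[DT]{DT} S.K. Donaldson and R.P. Thomas, {\em Gauge theory in higher dimensions}, in: The Geometric Universe, Oxford Univ. Press, 1998, 31--47.

\bibitem[D]{D} J. Driscoll, {\em Deformations of asymptotically conical $G_2$-instantons}, arXiv:1911.01991.

\bibitem[GKS]{GKS} M. Gursky, C.L. Kelleher and J. Streets, {\em A conformally invariant gap theorem in Yang-Mills theory}, Comm. Math. Phys. {\bf 361} (2018), arXiv:1708.01157.

\bibitem[HILP]{HILP} D. Harland, T.A. Ivanova, O. Lechtenfeld and A.D. Popov, {\em Yang-Mills flows on nearly K\"ahler manifolds and $G_2$-instantons}, Comm. Math. Phys. {\bf 300} (2010), 185--204.

\bibitem[INSZ]{INSZ} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, {\em Uniqueness of degree-one Ginzburg--Landau vortex in the unit ball in dimensions $N\geq7$}, C. R. Math. Acad. Sci. Paris {\bf 356} (2018), 922--926.

\bibitem[LO]{LO} J.D. Lotay and G. Oliveira, {\em $SU(2)^2$-invariant $G_2$-instantons}, Math. Ann. {\bf 371} (2018), 961--1011, arXiv:1608.07789.

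\bibitem[P]{P} P. Price, {\em A monotonicity formula for Yang-Mills fields}, Manuscripta Math. {\bf 43} (1983), 131--166.

\bibitem[ST]{ST} J. Stein and M. Turner, {\em $G_2$-instantons on the spinor bundle of the $3$-sphere}, J. Geom. Anal. {\bf 34} (2024), arXiv:2303.07967.

\bibitem[U]{U} K. Uhlenbeck, {\em Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. {\bf 83} (1982), 31--42.

\end{thebibliography}

\end{document}
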